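\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{notation}[subsubsection]{Notation}
\newtheorem{construction}[subsubsection]{Construction}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\CHur}{CHur}
\DeclareMathOperator{\THur}{THur}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hofib}{hofib}
\newcommand{\ZZ}{\mathbb Z}
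\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\bX}{\mathbf X}
\newcommand{\cut}{\backslash}

\title{Stability and stable homology for arbitrary Hurwitz modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the integral homology of a Hurwitz module stabilizes in every finite direction, with no hypothesis on the module, in an explicit range of optimal slope. We identify the stable value integrally. For finite modules, we also identify it, away from finitely many primes, with the homology of a space of labeled configurations. As a consequence, the formula of Landesman and Levy for the stable homology of Hurwitz spaces must be twisted by a finite abelian group. The twist is nontrivial for a group of order $32$, and trivial in the cases used in their applications.
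\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hurwitz modules are systems of covering spaces of the configuration spaces of a surface. The basic examples parameterize branched $G$-covers of a punctured curve. Landesman and Levy \cite{LL25b} show that the homology of a finite \emph{bijective} Hurwitz module stabilizes as the number of branch points of one type grows, and they state a formula for the stable value, away from finitely many primes, in terms of a quotient rack.

In this paper we treat all Hurwitz modules. We prove stability in a range of optimal slope (Theorem~\ref{thm:stability}), and we compute the stable value both integrally (Theorem~\ref{thm:integral}) and away from finitely many primes (Theorem~\ref{thm:value}). The answer is not always the one given by the quotient rack. For Hurwitz spaces we determine the missing twist (Theorem~\ref{thm:twist}) and show that it occurs (Theorem~\ref{thm:counterexample}).

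\subsection{Homological stability results}

\begin{notation}\label{not:main}
Let $c$ be a rack. We write $x^y$ for $y\triangleright x$, and $\iota_y$ for the rack automorphism $x\mapsto x^y$. The $\iota_y$ generate a subgroup $\Inn(c)$ of the group $\Aut(c)$ of rack automorphisms. Its orbits are the \emph{components} of $c$, and $c$ is \emph{connected} if there is only one.

Let $\Sigma$ be a connected oriented surface of genus $g$ with $f$ punctures and one boundary circle. Put $r=2g+f$ and $B_n(\Sigma)=\pi_1\Conf_n(\Sigma)$. As in \cite[Definition 2.1.1]{LL25b}, a \emph{Hurwitz module} $S$ over $c$ is a set $T_0$ with actions of $B_n(\Sigma)$ on $c^n\times T_0$ for all $n$, subject to one axiom: the subgroup $B_i\times B_{n-i}(\Sigma)$ acts factorwise on $c^i\times(c^{n-i}\times T_0)$, with the half twists in $B_i$ acting by $(x,y)\mapsto(y,x^y)$. Let $\Hur_n\to\Conf_n(\Sigma)$ be the associated covering space.

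Fix a finite nonempty subset $c_1\subset c$ such that $\Inn(c)$ preserves $c_1$ and $B_1(\Sigma)$ preserves $c_1\times T_0$. The minimal such subsets are called \emph{$S$-components}. Let $\Hur_{n,m}\subset\Hur_{n+m}$ be the locus where exactly $n$ labels lie in $c_1$. Neither $c$ nor $T_0$ is assumed finite.
\end{notation}

A module is \emph{bijective} \cite[Definition 2.1.2]{LL25b} if, for every $\gamma\in B_1(\Sigma)$, the first coordinate of $\gamma(x,t)$ is a bijective function of $x$ and the second is a bijective function of $t$. This is restrictive even for covers of surfaces.

\begin{example}\label{ex:covers}
Let $c$ be a union of conjugacy classes in a finite group $G$. Branched $G$-covers of $\Sigma$ with local monodromy in $c$, trivialized at a boundary point, form a Hurwitz module with $T_0=\Hom(\pi_1\Sigma,G)$. Take $\Sigma$ to be a punctured disc and $c$ the transpositions in $S_3$. A generator $\gamma$ of $B_1(\Sigma)$ acts on $c\times c\subset c\times T_0$ as the square of the half twist, which has order $3$. Hence $\gamma^{-1}(x,t)=(t,x^t)$, and the module is not bijective.
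\end{example}

In Section~\ref{sec:modules} we attach to each point of $\Hur_{n,m}$, lying over a configuration $P$, a local system on $\Sigma-P$ with fiber $c_1$. We call a component \emph{transitive} if the monodromy of this local system is transitive, and we write $\THur_{n,m}$ for the union of the transitive components. When $c$ is finite and $c_1$ is an $S$-component, it contains the space $\CHur_{n,m}$ of \cite{LL25b}, which is the union of the components lying in no proper submodule.

\begin{theorem}\label{thm:stability}
With notation as in Notation~\ref{not:main}, let $x\in c_1$. The map
\[
H_i(\THur_{n,m};\ZZ)\longrightarrow H_i(\THur_{n+1,m};\ZZ)
\]
given by adding a point labeled $x$ is surjective for $n\ge 3(i+|c_1|-1)$ and bijective for $n\ge 3(i+|c_1|)$. If $c$ is finite and $c_1$ is an $S$-component, the bijectivity also holds for $\CHur_{n,m}$. The coefficient $3$ of $i$ cannot be lowered.
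\end{theorem}

We prove this in \S\ref{subsec:stability-proof}.

\begin{remark}
Stability for Hurwitz spaces was proved by Ellenberg, Venkatesh and Westerland \cite{EVW16} under a non-splitting hypothesis. It was extended to surfaces, under that hypothesis, in \cite{EL23}, and to all finite racks in \cite{LL25a}. The closest result to Theorem~\ref{thm:stability} is \cite[Theorem 1.4.8]{LL25b}. It treats finite bijective modules in a range $n>Ii+J$, where $I$ and $J$ depend on $|c_1|$ and on the orders of the $\iota_x$. For the disc and rational coefficients, Ma \cite{Ma26} obtains explicit ranges whose slope depends on the rack. He expects the coefficient $3$ for transpositions in $S_3$, and proves $29/9$.
\end{remark}

\subsection{The stable homology}

We first describe the stable value integrally. Let $Bc_1$ denote the rack space of $c_1$; the model we use is recalled in Construction~\ref{con:scanning}. There we also define a space $\cE_m$, obtained from $\coprod_n\Hur_{n,m}$ by letting points labeled in $c_1$ leave $\Sigma$ through a boundary interval, and a restriction map $\pi\colon\cE_m\to Bc_1$.

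\begin{theorem}\label{thm:integral}
With notation as in Notation~\ref{not:main}, the following hold.
\begin{enumerate}
\item The space $\cE_m$ is a fiber bundle over $\Conf_m(\Sigma)$. Its fiber is weakly equivalent to a covering space of $(Bc_1)^{r+m}$ whose set of sheets is $(c-c_1)^m\times T_0$.
\item For $n\ge3(i+|c_1|)$, each transitive component of $\Hur_{n,m}$ maps to a component of $\hofib(\pi)$ by an isomorphism on $H_i(-;\ZZ)$.
\end{enumerate}
\end{theorem}

We prove this in Section~\ref{sec:scanning}. After inverting some primes, the answer can be expressed by configuration spaces. We need two definitions.

\begin{definition}\label{def:flat}
Let $Z\subset\Hur_{n,m}$ be a transitive component. Remembering the set $P'$ of points labeled outside $c_1$ gives a fiber bundle $Z\to\Conf_m(\Sigma)$. Factor it as
\[
Z\longrightarrow Y\longrightarrow\Conf_m(\Sigma),
\]
where the first map has connected fibers and the second is a covering. A point of $Y$ determines a connected covering $\widetilde\Sigma\to\Sigma-P'$ whose sheets are the components of the rack $c_1$, see \S\ref{subsec:fibers}. Let $Z^\flat\to Y$ be the bundle whose fiber is the space of $n$-point configurations in $\Sigma-P'$ with a lift of each point to $\widetilde\Sigma$. There is a natural map $Z\to Z^\flat$. If $c_1$ is a connected rack, then $Z^\flat=\Conf_{n,m}(\Sigma)\times_{\Conf_m(\Sigma)}Y$, where $\Conf_{n,m}$ is the two-colored configuration space.
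\end{definition}

\begin{definition}\label{def:exponent}
Write $y^{(e)}$ for the word consisting of $e$ copies of $y$. An integer $e\ge1$ is an \emph{exponent} if, for every $y\in c_1$ and every $h\in\coprod_n\Hur_n$, moving the $e$ new points of $y^{(e)}\cdot h$ as one cluster around a loop always gives an element of the form $w\cdot h$.
\end{definition}

An exponent exists whenever $c$ and $T_0$ are finite (Lemma~\ref{lem:exponent}). In Example~\ref{ex:covers}, any common multiple of the orders of the elements of $c_1$ is an exponent.

\begin{theorem}\label{thm:value}
Let $e$ be an exponent and let $k=\ZZ[1/(e\cdot|\Inn(c_1)|)]$. For every transitive component $Z\subset\Hur_{n,m}$ with $n\ge3(i+|c_1|)$, the map $H_i(Z;k)\to H_i(Z^\flat;k)$ is an isomorphism.
\end{theorem}

We prove this in \S\ref{subsec:value-proof}.

\subsection{Hurwitz spaces}

Now let $\Sigma$ be a disc, $T_0$ a point, $c$ a finite rack and $c_1$ a component of $c$. Let $G^{c_1}_c\subset\Inn(c)$ be generated by the $\iota_y$ with $y\in c_1$, and let $c/c_1$ be the rack of $G^{c_1}_c$-orbits in $c$. For a transitive component $Z\subset\Hur_{n,m}$, let $Z'$ be its image in the Hurwitz space of $c/c_1$. Forgetting the $n$ points coming from $c_1$ maps $Z'$ onto a component $Y_0$ of the Hurwitz space of $(c-c_1)/c_1$.

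\begin{theorem}\label{thm:twist}
For $n\ge3|c_1|$, the covering $Y\to Y_0$ is Galois, with a finite abelian group $A$. If $k=\ZZ[1/|G^{c_1}_c|]$ and $n\ge3(i+|c_1|)$, then
\[
H_i(Z;k)\simeq H_i(Z';k[A]),
\]
where the local system $k[A]$ is pulled back from $Y_0$.
\end{theorem}

The statement of \cite[Theorem 1.4.6]{LL25b} has $H_i(Z';k)$ on the right. The next result shows that this statement, and its generalization \cite[Theorem 1.4.9]{LL25b}, are false without the twist.

\begin{theorem}\label{thm:counterexample}
Let $G$ be the group of invertible affine maps of $\ZZ/8$, and let $c$ be the union of the conjugacy classes $c_1,c_2,c_3$ of
\[
v\mapsto v+1,\qquad v\mapsto 5v,\qquad v\mapsto 3v+1.
\]
For every $n\ge1$, every component $Z$ with $n$, $1$ and $2$ labels in $c_1$, $c_2$ and $c_3$ lies in $\CHur_{n,3}$ and satisfies $\dim H_1(Z;\QQ)>\dim H_1(Z';\QQ)$.
\end{theorem}

The twist vanishes in the cases used for the three applications in \cite{LL25b}, and in the case used by Bianchi \cite[\S4.3]{Bia26}.

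\begin{corollary}\label{cor:untwisted}
In each of the following cases, $Z^\flat$ is the configuration space of $\Sigma$ colored by the components of $c$, for every transitive $Z$ with $n\ge3|c_1|$:
\begin{enumerate}
\item $c=c_1$ is connected and $S$ is arbitrary;
\item $\Sigma$ is a disc, $T_0$ is a point, $c$ is finite, and $c_1$ is a component with $G^{c_1}_c=\Inn(c)$;
\item $S$ is as in Example~\ref{ex:covers} and $c_1$ is a conjugacy class generating $G$.
\end{enumerate}
\end{corollary}

These three results are proved in Section~\ref{sec:spaces}.

\subsection{Summary of the proofs}

The module axiom alone forces every point of a Hurwitz module to carry a local system of racks, and this replaces bijectivity. Once bijectivity is dropped, the points labeled outside $c_1$ can be regarded as punctures, which reduces most questions to the case $c=c_1$.

For stability we study the complex of arcs whose labels lie in a subset $X\subset c$. For $X=c$ it is a version of the $\mathcal K$-complex of \cite{EVW16}. For general $X$ we first show that its homology vanishes eventually, by moving a cluster with trivial monodromy around the surface. The pigeonhole argument producing the cluster comes from \cite{EVW16}, and subsurfaces with trivial monodromy play a related role in \cite{Put23}. We then remove labels from $X$ one at a time. The idea of turning eventual vanishing into a range one element at a time is due to Landesman and Levy \cite{LL25a}. The slope comes from applying the relation $xy=yx^y$ when $x$ acts by zero while $y$ and $x^y$ act surjectively.

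For the stable value we use scanning in the style of McDuff and Segal \cite{McD75,MS76}, which was applied to Hurwitz spaces in \cite{EVW12,RW20} and to Hurwitz modules in \cite[\S3]{LL25b}. It reduces Theorem~\ref{thm:value} to a statement about rack spaces. No theorem of \cite{LL25a,LL25b} is used in our proofs.

\subsection{Outline}

Section~\ref{sec:modules} constructs the local systems. Section~\ref{sec:arcs} introduces the arc complexes, and Section~\ref{sec:stability} proves stability. Sections~\ref{sec:scanning} and~\ref{sec:value} compute the stable homology. Section~\ref{sec:spaces} specializes to Hurwitz spaces, and Section~\ref{sec:questions} lists some questions.

\section{Hurwitz modules and colorings}\label{sec:modules}

The main result of this section is Proposition~\ref{prop:coloring}, which maps every Hurwitz module over a finite rack to a module of local systems.

\subsection{Conventions}

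We replace punctures by boundary circles, and view $\Sigma$ as a disc with $r$ bands, each having a side on the original boundary circle. The disc contains a square $Q=[0,1]^2$, attached to the rest of $\Sigma$ along its right side. The bottom side of $Q$ is the \emph{base} and the left side is the \emph{exit}.

The set $c^n\times T_0$ is the fiber of $\Hur_n$ over a horizontal row of points in $Q$. When a point labeled $x$ passes above a point labeled $y$ from left to right, its label becomes $x^y$, and the lower label does not change. We write $x\cdot h$ for the result of adding a point labeled $x$ at the far left of $h$.

Put $\theta(x)=x^x$. The map $\theta$ is a rack automorphism, it is central in $\Aut(c)$, and $\iota_{\theta x}=\iota_x$.

\subsection{Colorings}

In this subsection $c$ is finite. Fix a nowhere vanishing vector field on $\Sigma$ that points down on $Q$. It gives a tangential base point at each point of $\Sigma$.

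\begin{definition}
A \emph{coloring} of a configuration $P$ consists of a local system of racks on $\Sigma-P$, identified with $c$ along the base, together with an element $x_p$ of the stalk at the tangential base point of each $p\in P$. We require the clockwise monodromy around $p$ to be $\iota_{x_p}$.
\end{definition}

Isomorphism classes of colorings form a covering space of $\Conf_n(\Sigma)$. A coloring of a row of points in $Q$ is freely determined by the $x_p$, transported straight down to the base, and by the monodromy along the bands. Hence colorings form a Hurwitz module, with $0$-set $U_0=\Aut(c)^r$.

\begin{proposition}\label{prop:coloring}
For every Hurwitz module over $c$, there is a unique map $T_0\to U_0$ for which all the induced maps $c^n\times T_0\to c^n\times U_0$ are $B_n(\Sigma)$-equivariant.
\end{proposition}

\begin{proof}
Let $h\in\Hur_n$, and let $\gamma$ be an embedded arc with both feet on the base that misses the points of $h$. Define $\rho^\gamma_h\colon c\to c$ as follows. Form $x\cdot h$ and slide the new point along the base, beneath all other points, to the left foot of $\gamma$. Drag it along $\gamma$, slide it back along the base, and read its label. This map is locally constant in the pair $(h,\gamma)$.

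Choose disjoint such arcs $\gamma_1,\dots,\gamma_r$, one through each band, whose legs rise from the base and turn right out of $Q$. For $t\in T_0$, put $\rho^l_t=\rho^{\gamma_l}_t$. Let $K_j\in B_1(\Sigma)$ drag a point along $\gamma_j$. The group $B_n(\Sigma)$ is generated by the half twists and by the $K_j$ acting on the last point.

Suppose $h=(y,t)$ has its single point just above the base. By the module axiom,
\begin{equation}\label{eq:three}
\rho^{\gamma_l}_h=\rho^l_t,\qquad \rho^{\gamma_l}_h=\rho^l_t\circ\iota_y,\qquad\text{or}\qquad \rho^{\gamma_l}_h=\iota_y^{-1}\circ\rho^l_t\circ\iota_y,
\end{equation}
according as the point lies to the left of, between, or to the right of the feet of $\gamma_l$.

Write $K_j(y,t)=(y',t')$, so that $y'=\rho^j_t(y)$. Dragging the point along $\gamma_j$ does not change $\rho^\gamma_h$ for any $\gamma$ disjoint from $\gamma_j$. Applying this and \eqref{eq:three} to the two parallel copies of $\gamma_j$ gives
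\begin{equation}\label{eq:parallel}
\iota_{y'}\circ\rho^j_t=\rho^j_{t'}\circ\iota_{y'}=\rho^j_t\circ\iota_y.
\end{equation}
The equality of the outer terms says that $\rho^j_t$ is a rack endomorphism. The first equality, evaluated at $y$, shows that $\theta(y')$ lies in the image of $\rho^j_{t'}$. Since $(y',t')$ is arbitrary, every $\rho^j_{t'}$ is surjective, hence an automorphism.

We obtain a map $\rho\colon T_0\to\Aut(c)^r$. By \eqref{eq:parallel}, and by \eqref{eq:three} for $l\ne j$, the pair $(y',\rho(t'))$ is determined by $(y,\rho(t))$ through formulas that are the same for all Hurwitz modules. For the module of colorings, $\rho^j_t$ is the monodromy of $t$ along $\gamma_j$ composed with a fixed power of $\theta$. This power accounts for the turning of $\gamma_j$ against the vector field, since a meridian of $p$ acts on $x_p$ by $\theta$. Thus $\rho$ is a bijection for colorings, and the unique map $T_0\to U_0$ commuting with $\rho$ is equivariant for all the generators. Conversely, any equivariant map commutes with $\rho$.
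\end{proof}

Let $G(h)\subset\Aut(c)$ be the monodromy group of the coloring underlying $h$. It is constant on components, and
\begin{equation}\label{eq:group}
G(x\cdot h)=\langle\iota_x,G(h)\rangle.
\end{equation}

\subsection{Treating the other points as punctures}\label{subsec:fibers}

We return to Notation~\ref{not:main}. Up to homotopy, we may require the set $P'$ of points labeled outside $c_1$ to avoid $Q$. The fibers over $P'$ of the bundles $\Hur_{n,m}\to\Conf_m(\Sigma)$, for varying $n$, then form a Hurwitz module over $c_1$ on $\Sigma-P'$, with $0$-set $(c-c_1)^m\times T_0$. We call it the \emph{fiber module}.

Proposition~\ref{prop:coloring}, applied to the fiber module, gives the local system with fiber $c_1$ used in the introduction. By uniqueness, it varies continuously with $P'$. Now replace each stalk by its set of components. The resulting covering has trivial monodromy around the $n$ points labeled in $c_1$, so it extends to a covering $\widetilde\Sigma$ of $\Sigma-P'$, and each $x_p$ gives a lift of $p$. Moving or adding points labeled in $c_1$ does not change $\widetilde\Sigma$. This defines the map $Z\to Z^\flat$ of Definition~\ref{def:flat}.

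\begin{lemma}\label{lem:chur}
Suppose $c$ is finite and $c_1$ is an $S$-component. Then $\CHur_{n,m}\subset\THur_{n,m}$. If $h\in\THur_{n,m}$ with $n\ge1$ and $x\in c_1$, then $h\in\CHur_{n,m}$ if and only if $x\cdot h\in\CHur_{n+1,m}$.
\end{lemma}

\begin{proof}
We use colorings by all of $c$. By uniqueness, they restrict to the colorings by $c_1$ above. By \eqref{eq:group}, the elements $h'$ with $G(h')\subset G(h)$ form a submodule containing $h$, over the subrack $\{x:\iota_x\in G(h)\}$. If $h\in\CHur_{n,m}$, this submodule is everything. Then the orbits of $G(h)$ are preserved by all $\iota_x$, by $\theta$, and by all $\rho^j_t$, so they are the $S$-components.

For the second claim, the rack of a submodule containing $h$ is preserved by $G(h)$ and meets $c_1$, so it contains $c_1$. Hence $h$ and $x\cdot h$ lie in the same submodules.
\end{proof}

\section{Arc complexes}\label{sec:arcs}

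Throughout this section, $c=c_1$ is finite and $m=0$. We prove two vanishing results, Propositions~\ref{prop:all-labels} and~\ref{prop:eventual}, which are combined in Section~\ref{sec:stability}.

\subsection{Defining the complexes}

An \emph{arc} of $h\in\Hur_n$ is an isotopy class of embedded arcs from the base to a point of $h$, missing the other points. A \emph{system} $\sigma=(a_1,\dots,a_p)$ is a possibly empty set of disjoint arcs with distinct endpoints, ordered from left to right along the base.

Contracting the arcs identifies the space of configurations with a system of $p$ arcs, up to homotopy, with $\Conf_{n-p}(\Sigma)$. It therefore identifies the space of pairs $(h,\sigma)$ with $c^p\times\Hur_{n-p}$. We write this as
\[
h=x_1\cdots x_p\cdot(h\cut\sigma)
\]
and call $x_j$ the \emph{label} of $a_j$. If we forget $a_j$, its endpoint passes above the later points. So the remaining labels do not change, and
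\begin{equation}\label{eq:face}
h\cut(\sigma-a_j)=x_j^{x_{j+1}\cdots x_p}\cdot(h\cut\sigma).
\end{equation}
Let $o(h)$ be the number of orbits of $G(h)$ on $c$. We call $\sigma$ \emph{nonseparating} if $o(h\cut\sigma)=o(h)$. By \eqref{eq:group} and \eqref{eq:face}, subsystems of nonseparating systems are nonseparating.

\begin{definition}
Let $\bX=(X_0,\dots,X_s)$ be a list of subsets of $c$. The complex $C^{\bX}(h)$ has as a basis in degree $p$ the nonseparating systems of $p$ arcs, divided into $s+1$ consecutive and possibly empty blocks, such that the labels in block $j$ lie in $X_j$. The differential is the alternating sum of the omissions of one arc. For a list with one entry we write $C^X(h)$. These complexes form local systems on $\Hur_n$, and we denote their hyperhomology by
\[
\cH^{\bX}_i(n)=H_i(\THur_n;C^{\bX}).
\]
\end{definition}

The complex $C^{\bX}(h)$ depends only on the coloring underlying $h$. The complex $C^X(h)$ is the augmented chain complex of a simplicial complex, shifted by one.

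We will often use the following description of links. Let $\tau$ be a nonseparating system with labels $y_1,\dots,y_q$. Consider the nonseparating systems containing $\tau$ whose other arcs have labels in $X$, with the differential that omits only those other arcs. They lie in the $q+1$ gaps of $\tau$, so by \eqref{eq:face} this complex is
\begin{equation}\label{eq:link}
C^{\bX}(h\cut\tau)[q],\qquad \bX=(X^{y_1\cdots y_q},\dots,X^{y_q},X).
\end{equation}
The pairs $(h,\tau)$ with $h$ transitive and $\tau$ nonseparating with given labels form a covering space of $\THur_n$ equivalent to $\THur_{n-q}$. Hence the sum of the complexes \eqref{eq:link} over such $\tau$ has hyperhomology $\cH^{\bX}_{*-q}(n-q)$.

\begin{lemma}\label{lem:blocks}
Suppose the last entry of $\bX$ is $X$, and include $C^X(h)$ in $C^{\bX}(h)$ as the last block. The quotient has a natural finite filtration whose graded pieces are sums of complexes $C^X(h\cut\tau)[p]$, with $\tau$ nonseparating of size $p\ge1$. In particular, $\cH^X_i(n)\to\cH^{\bX}_i(n)$ is surjective if $\cH^X_{i-p}(n-p)=0$ for all $p\ge1$.
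\end{lemma}

\begin{proof}
Filter by the size of the system $\tau$ of arcs outside the last block.
\end{proof}

For $h$ transitive and $y\in c$, keeping all arcs to the right of the new point gives a map $y\colon C^X(h)\to C^X(y\cdot h)$. It induces $y\colon\cH^X_i(n)\to\cH^X_i(n+1)$. This includes the case $X=\emptyset$, where $\cH^\emptyset_i(n)=H_i(\THur_n;\ZZ)$.

\begin{lemma}\label{lem:operators}
If $y\in X$, then $y\colon C^X(h)\to C^X(y\cdot h)$ is naturally nullhomotopic. For all $x,y\in c$, the operators on $\cH^X_i$ satisfy
\[
x\cdot y=y\cdot x^y\qquad\text{and}\qquad (y-\theta y)\cdot\theta y=0.
\]
\end{lemma}

\begin{proof}
Adjoining the vertical arc to the new point is a nullhomotopy. The half twist of the two new points misses all the arcs and gives the first relation. The second is the first applied to the pair $(y,\theta y)$, since $y^{\theta y}=\theta y$.
\end{proof}

\subsection{Arcs with arbitrary labels}

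Let $\cA(h)$ be the complex of all systems, separating or not. Hatcher and Wahl \cite[Proposition 7.2]{HW10} show that the simplicial complex of disjoint arcs from a boundary point of a connected surface to distinct points of an $n$-element set is $(n-2)$-connected. Thus $H_i(\cA(h))=0$ for $i<n$.

\begin{proposition}\label{prop:all-labels}
For $h\in\Hur_n$, we have $H_i(C^c(h))=0$ for $i<n-|c|+o(h)$. Consequently $\cH^c_i(n)=0$ for $n>i+|c|-1$.
\end{proposition}

\begin{proof}
We use descending induction on $o(h)$. If $o(h)=|c|$, then $C^c(h)=\cA(h)$.

Let $\sigma$ be a system with labels $x_1,\dots,x_p$. Put $u_j=x_j^{x_{j+1}\cdots x_p}$, and let $H\subset\Aut(c)$ be the subgroup preserving each orbit of $G(h\cut\sigma)$. Call $a_j$ \emph{inessential} if $\iota_{u_j}\in H$. By \eqref{eq:face}, omitting $a_j$ preserves $o(h\cut\sigma)$ if $a_j$ is inessential, and lowers it otherwise. Omitting an inessential $a_j$ preserves $H$ and the $u_l$ with $l>j$, and replaces $u_l$ by $u_l^{u_j}$ for $l<j$. So it does not affect which of the other arcs are inessential. Hence the subsystems $\sigma'\subset\sigma$ with $o(h\cut\sigma')=o(h\cut\sigma)$ are exactly those containing the system $\tau$ of essential arcs.

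Now filter $\cA(h)/C^c(h)$ by $o(h\cut\sigma)$. By the previous paragraph and \eqref{eq:link}, the graded pieces are sums of complexes $C^{(c,\dots,c)}(h\cut\tau)[|\tau|]$ with $o(h\cut\tau)>o(h)$. By induction and Lemma~\ref{lem:blocks}, these have no homology in degrees at most $n-|c|+o(h)$. The long exact sequence gives the first claim, and the hyperhomology spectral sequence gives the second.
\end{proof}

\subsection{Moving a cluster}

\begin{proposition}\label{prop:eventual}
Let $X\subset c$ be nonempty and let $i\ge0$. For all sufficiently large $n$ and all $h\in\THur_n$, we have $H_i(C^X(h))=0$. Consequently $\cH^X_i(n)=0$ for all sufficiently large $n$.
\end{proposition}

\begin{proof}
We may work in the module of colorings, and we use induction on $i$. Put $e=|\Aut(c)|$.

Filter $C^c(h)$ by the number $q$ of arcs labeled outside $X$. The piece with $q=0$ is $C^X(h)$, and the other graded pieces are given by \eqref{eq:link}. Let $n$ be large. By induction and Lemma~\ref{lem:blocks}, the pieces with $q\ge2$ have no homology in degree $i+1$. For $q=1$, the homology in degree $i+1$ is generated by the groups $H_i(C^X(h\cut a))$, for nonseparating arcs $a$. Since $H_i(C^c(h))=0$, the images of these groups generate $H_i(C^X(h))$.

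Repeating this $e|c|$ times, we see that $H_i(C^X(h))$ is generated by classes coming from $h\cut\tau$, with $\tau$ nonseparating of size $e|c|$. Some $e$ arcs of $\tau$ have the same label. So it suffices to show that if $h=y^{(e)}\cdot h'$ with $h'$ transitive, then every $i$-cycle $z$ of $C^X(h')$ bounds in $C^X(h)$.

For each arc $a$ occurring in $z$, write $z=a*u_a+v_a$, where $*$ is the simplicial join and $a$ does not occur in $v_a$. Then $u_a$ is an $(i-1)$-cycle in the link of $a$. By \eqref{eq:link}, Lemma~\ref{lem:blocks} and induction, $u_a=\partial w_a$ for a chain $w_a$ in that link. Choose pairwise transverse representatives of the finitely many arcs occurring in $z$ and the $w_a$, so that arcs in a common system are disjoint. Geodesic representatives for a hyperbolic metric provide such a choice.

Put the $e$ new points in a very small disc $D$. The monodromy around $D$ is $\iota_y^e=1$. So when $D$ moves, parallel to the vector field and avoiding the points of $h'$, the coloring outside $D$ remains that of $h'$. As long as $D$ misses the chosen representatives, their labels are unchanged and the systems they form remain nonseparating. Thus $z$ defines a cycle for each such position of $D$.

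Suppose $D$ crosses an arc $a$ of $z$, away from the other arcs. Parallel transport pushes $a$ ahead of $D$, to an arc $a'$ that is isotopic to $a$ once $D$ is forgotten. In particular $a'$ has the same label as $a$, and both can be joined to $w_a$. The transported cycle and the cycle defined by $z$ after the crossing differ by
\[
a'*u_a-a*u_a=\partial(a*w_a-a'*w_a).
\]
Hence the homology class defined by $z$ is preserved by parallel transport along any generic path of $D$.

Since $G(h')$ is transitive, there is a loop whose monodromy carries $y$ to some $x\in X$. Moving $D$ around it gives an isomorphism $C^X(y^{(e)}\cdot h')\simeq C^X(x^{(e)}\cdot h')$ that takes the class of $z$ to the class of $z$. The latter vanishes by Lemma~\ref{lem:operators}.
\end{proof}

\section{Proving homological stability}\label{sec:stability}

We now make Proposition~\ref{prop:eventual} quantitative and deduce Theorem~\ref{thm:stability}. Until \S\ref{subsec:stability-proof} we continue to assume $c=c_1$.

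\subsection{Removing one label at a time}

\begin{proposition}\label{prop:range}
Let $X\subset c$ be nonempty and put $J=3|c|-2|X|-1$. Then $\cH^X_i(n)=0$ for $n>3i+J$.
\end{proposition}

\begin{proof}
We use descending induction on $|X|$, starting from Proposition~\ref{prop:all-labels}. For fixed $X\ne c$ we use induction on $i$. Put $N(n)=\cH^X_i(n)$.

Let $y\notin X$. Filtering $C^{X\cup\{y\}}$ by the number of arcs labeled $y$ gives a spectral sequence
\[
E^1_{q,j}(n)=\cH_j^{(\iota_y^qX,\dots,\iota_yX,X)}(n-q)\ \Longrightarrow\ \cH^{X\cup\{y\}}_{q+j}(n).
\]
The two inductive hypotheses and Lemma~\ref{lem:blocks} give the following.
\begin{enumerate}
\item[(a)] The abutment vanishes in total degree $d$ if $n>3d+J-2$.
\item[(b)] For $j<i$, we have $E^1_{q,j}(n)=0$ if $n-q>3j+J$.
\item[(c)] The map $N(n-q)\to E^1_{q,i}(n)$ is surjective if $n-q>3i+J-2$.
\end{enumerate}
The maps in (c) come from the subcomplex in which the arcs labeled $y$ lie to the left of all the others. By \eqref{eq:face}, they form, up to signs, a map of complexes from
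\begin{equation}\label{eq:row}
N(n-2)\xrightarrow{\ y-\theta y\ }N(n-1)\xrightarrow{\ y\ }N(n)
\end{equation}
to $E^1_{2,i}(n)\to E^1_{1,i}(n)\to E^1_{0,i}(n)=N(n)$.

Let $n\ge3i+J$. Then $E^\infty_{0,i}(n)=0$ by (a), and $E^1_{q,i+1-q}(n)=0$ for $q\ge2$ by (b). Together with (c), this shows that
\begin{equation}\label{eq:onto}
y\colon N(n-1)\to N(n)\text{ is surjective for all }y\notin X\text{ and }n\ge3i+J.
\end{equation}
Now let $n>3i+J$. There are two cases.

First suppose there are $x\in X$ and $y\notin X$ with $x^y\notin X$. The map $x\cdot y=y\cdot x^y$ from $N(n-2)$ to $N(n)$ is zero by Lemma~\ref{lem:operators} and surjective by \eqref{eq:onto}. Hence $N(n)=0$.

Otherwise, choose any $y\notin X$. Then $\iota_yX=X$, and so $\theta y\notin X$. We claim that $y\colon N(n)\to N(n+1)$ is injective. We have $E^\infty_{1,i}(n+1)=0$ by (a), and $E^1_{q,i+2-q}(n+1)=0$ for $q\ge3$ by (b). Therefore
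\[
E^1_{2,i}(n+1)\to E^1_{1,i}(n+1)\to N(n+1)
\]
is exact. By (c), the group $N(n-1)$ surjects onto the first term. The group $N(n)$ injects into the second term $\cH^{(X,X)}_i(n)$, because merging the two blocks is a retraction. So by \eqref{eq:row}, the kernel of $y$ on $N(n)$ is $(y-\theta y)N(n-1)$. By \eqref{eq:onto} this equals $(y-\theta y)\cdot\theta y\cdot N(n-2)$, which vanishes by Lemma~\ref{lem:operators}. This proves the claim for all $n>3i+J$. Since $N(n')=0$ for large $n'$ by Proposition~\ref{prop:eventual}, we conclude that $N(n)=0$.
\end{proof}

The last step is Quillen's spectral sequence argument, with some care because $\theta y$ may differ from $y$.

\begin{proposition}\label{prop:stability}
Put $J=3|c|-3$ and $H_i(n)=H_i(\THur_n;\ZZ)$. For every $y\in c$, the map $y\colon H_i(n-1)\to H_i(n)$ is surjective for $n>3i+J$ and injective for $n>3i+J+3$.
\end{proposition}

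\begin{proof}
Filtering $C^{\{y\}}$ by the number of arcs gives a spectral sequence with
\[
E^1_{q,j}=H_j(n-q),\qquad d^1=\pm\sum_{l=0}^{q-1}(-1)^l\,\theta^ly.
\]
By Proposition~\ref{prop:range}, its abutment vanishes in total degree $d$ if $n>3d+J$.

We use induction on $i$, for all $y$ at once. By Lemma~\ref{lem:operators}, the surjectivity statement for $\theta y$ in degree $j$ implies that
\begin{equation}\label{eq:theta}
y=\theta y\text{ on }H_j(n')\text{ for }n'>3j+J.
\end{equation}
In that range, the differential leaving $E^1_{q,j}$ is $\pm y$ for $q$ odd and $0$ for $q$ even. Thus for $j<i$ we have $E^2_{q,j}=0$ if $q$ is even and $n-q\ge3j+J+2$, or if $q$ is odd and $n-q\ge3j+J+3$. If $q+j=d$ and $n>3d+J$, then $n-q\ge3j+J+2q+1$. If $q+j=d+1$ and $n>3d+J$, then $n-q\ge3j+J+2q-2$. In both cases $E^2_{q,j}=0$ whenever $q\ge2$ and $j<i$.

Taking $d=i$ gives $E^2_{0,i}=E^\infty_{0,i}=0$, which is the surjectivity. So \eqref{eq:theta} also holds for $j=i$. Taking $d=i+1$ gives $E^2_{1,i}=E^\infty_{1,i}=0$. The kernel of $y$ is then $(y-\theta y)H_i(n-2)$, which vanishes by \eqref{eq:theta}.
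\end{proof}

\subsection{Proof of Theorem~\ref{thm:stability}}\label{subsec:stability-proof}

The stabilization map $\THur_{n,m}\to\THur_{n+1,m}$ is a map of bundles over $\Conf_m(\Sigma)$. By Proposition~\ref{prop:stability} for the fiber module, the relative homology of the map on fibers vanishes in degrees at most $d$ when $n\ge3(d+|c_1|-1)$. The Serre spectral sequence gives the same vanishing for the total spaces. Taking $d=i$ and $d=i+1$ proves surjectivity and bijectivity. The statement for $\CHur$ follows from Lemma~\ref{lem:chur}.

For optimality, take the Hurwitz spaces of the rack $c=\ZZ/6$ with $x^y=x+1$. All components with $n\ge1$ are transitive. A half twist raises the sum of the labels by one. Let $\CC_\zeta$ be the character of $B_n$ sending each half twist to a primitive sixth root of unity $\zeta$. The sum of the labels gives surjections $H_i(\Hur_n;\CC)\to H_i(B_n;\CC_\zeta)$, compatible with adding a point labeled $0$. We have $H_i(B_{3i-1};\CC_\zeta)=0$, because the central full twist acts by $\zeta^{(3i-1)(3i-2)}\ne1$. On the other hand, $H_i(B_{3i};\CC_\zeta)\ne0$ for all $i\ge1$. This follows by universal coefficients from the main theorem of \cite{DPS01}, which shows that $H^{i+1}(B_{3i};\QQ[q^{\pm1}])$, with half twists acting by $-q$, has nonzero $(q^2+q+1)$-torsion. So stabilization is not surjective on $H_i$ for $n=3i-1$. \qed

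\section{Scanning arguments}\label{sec:scanning}

In this section we prove Theorem~\ref{thm:integral}.

\subsection{The scanning models}

\begin{construction}\label{con:scanning}
As a set, $\cE_m$ consists of all $h\in\coprod_n\Hur_{n,m}$ whose points labeled outside $c_1$ avoid $Q$. To obtain a basic neighborhood of $h$, let each point of $h$ vary in a small disc, and add an arbitrary configuration labeled by $c_1$ in a thin strip $(0,\epsilon)\times(0,1)$. Thus points may appear and disappear through the exit.

As a set, $Bc_1$ consists of the configurations labeled by $c_1$ in the interior of $Q$, that is, the points of the Hurwitz spaces of $c_1$. Basic neighborhoods are defined in the same way, using thin strips along both vertical sides of $Q$. The space $Bc_1$ is metrizable. Its basic neighborhoods are contractible, as one sees by pushing the strips out of $Q$.

Restriction to $Q$ defines $\pi\colon\cE_m\to Bc_1$. Each fiber of $\pi$ is equivalent to $\coprod_n\Hur_{n,m}$, and the fiber over the empty configuration gives the map $\Hur_{n,m}\to\hofib(\pi)$.
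\end{construction}

The space $Bc_1$ is a configuration model for the rack space of \cite{FRS07}, and we will use only the following description of its homology. The locus with exactly $p$ points on the middle vertical line of $Q$ has codimension $p$. It has trivial normal bundle, and its components are contractible and indexed by $c_1^p$. So this stratification computes the homology with coefficients in an $\Inn(c_1)$-module $W$ by the rack complex $W\otimes\ZZ[c_1]^{\otimes p}$. Its differential moves one point off the line to either side, and sends $(w;x_1,\dots,x_p)$ to
\begin{equation}\label{eq:rack}
\sum_{j=1}^p(-1)^j\Big[(w;x_1,\dots,\widehat{x_j},\dots,x_p)-(w^{x_j};x_1^{x_j},\dots,x_{j-1}^{x_j},x_{j+1},\dots,x_p)\Big].
\end{equation}
We write $[y]\in\pi_1(Bc_1)$ for the loop in which one point labeled $y$ crosses $Q$.

\subsection{Proof of Theorem~\ref{thm:integral}(1)}

By isotopy extension, $\cE_m$ is a bundle over $\Conf_m(\Sigma-Q)\cong\Conf_m(\Sigma)$, whose fiber is the space $\cE_0$ of the fiber module. So we may assume $m=0$ and $c=c_1$.

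In each band, choose an open square running across it, with its bottom side on the original boundary circle. We may assume the vector field points down on these squares. Trivialize each coloring along these bottom sides by transport from the base along the boundary, avoiding the exit. Restricting colorings to the squares then gives a continuous map $\beta\colon\cE_0\to(Bc)^r$.

The complement of the squares is a disc containing $Q$, and we can push all points in it out through the exit. This retracts $\beta^{-1}(b)$ onto the discrete set $T(b)$ of elements with no points outside the squares. If $V$ is a product of basic neighborhoods centered at $b$, the same argument retracts $\beta^{-1}(V)$ onto $T(b)$. For $b'\in V$, the resulting map $T(b')\to T(b)$ removes the extra points of $b'$ through the exit.

This map is a bijection. It suffices to treat one extra point, removed along an arc $a$ leaving its square through the adjacent side. The elements $h$ over the given configuration with given $h\cut a$ correspond to the possible labels $x\in c$ of $a$. The label of the point in its square is obtained from $x$ by parallel transport in the coloring of $h\cut a$, up to a fixed power of $\theta$. So exactly one $x$ gives the label prescribed by $b'$.

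Hence $\beta$ is a quasifibration over every member of a basis of open sets. It is therefore a quasifibration \cite[Satz 2.2]{DT58}. Its fiber over the empty configuration is equivalent to $T_0$. \qed

\subsection{Proof of Theorem~\ref{thm:integral}(2)}

Let $Z$ be a transitive component, and let $\cE$ be the component of $\cE_m$ containing it. Let $M$ be the corresponding union of components of $\coprod_n\Hur_{n,m}$. The group generated by $\Inn(c_1)$ and the monodromy group is constant on $\cE$, so it is transitive on $c_1$ everywhere on $M$.

Choose a word $u$ in $c_1$ that contains every element of $c_1$ and acts trivially on $c_1$. Define $s\colon\cE\to\cE$ by adding $u$ and sliding it along the base, beneath all other points, to a fixed position just outside $Q$. We make room for it by a self-embedding of $\Sigma$ supported outside $Q$. The labels in $Q$ do not change, so $\pi s=\pi$. Sliding $u$ back out through the exit shows that $s$ is homotopic to the identity. The mapping telescope of $s$ thus gives a map $\pi_\infty\colon\cE_\infty\to Bc_1$ with the same homotopy fiber as $\pi|_{\cE}$. Its actual fibers are equivalent to the telescope $M_\infty$ of multiplication by $u$ on $M$.

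Multiplication by $u$ takes $M$ into its transitive part. So by Theorem~\ref{thm:stability}, every element of $c_1$ acts invertibly on $H_*(M_\infty;\ZZ)$. Let $V$ be a basic neighborhood in $Bc_1$. Pushing the left strip out through the exit gives $\pi_\infty^{-1}(V)\simeq M_\infty$. For $b'\in V$, the inclusion of the fiber over $b'$ is then multiplication by the part of $b'$ in the right strip, and so it is a homology equivalence.

We now apply \cite[Proposition 5]{MS76}. It says that if the base is paracompact, and each of its points has arbitrarily small contractible neighborhoods over which all fiber inclusions are homology equivalences, then the fibers map to the homotopy fibers by homology equivalences. Hence $M_\infty\to\hofib(\pi|_{\cE})$ is a homology equivalence. Finally, by Theorem~\ref{thm:stability}, $Z$ maps to a component of $M_\infty$ by an isomorphism on $H_i$ when $n\ge3(i+|c_1|)$. \qed

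\section{Computing the stable homology}\label{sec:value}

We deduce Theorem~\ref{thm:value} from Theorem~\ref{thm:integral} by comparing a rack with its set of components.

\subsection{Rack spaces and exponents}

The homology computation in the next lemma is due to Etingof and Gra\~na \cite{EG03}, and the product on a covering of the rack space appears in the work of Clauwens \cite{Cla11}. We include a proof. The splitting it uses is also used in \cite[\S7]{LL25b}.

\begin{lemma}\label{lem:rack-space}
Let $c$ be a finite rack, and let $\bar c$ be its set of components, viewed as a trivial rack. Then $B\bar c$ is an $H$-space with fundamental group $\ZZ^{\bar c}$. The kernel and cokernel of $\pi_j(Bc)\to\pi_j(B\bar c)$ are finite for all $j\ge1$, and their orders are invertible in $k=\ZZ[1/|\Inn(c)|]$.
\end{lemma}

\begin{proof}
Put $G=\Inn(c)$. Let $\Omega\to Bc$ be the $G$-covering whose points also carry a trivialization of the coloring along the top of $Q$, differing by an element of $G$ from one transported from the base. It is connected, since the $\iota_y$ generate $G$. Vertical stacking makes $\Omega$ an $H$-space. Deck transformations are, up to homotopy, multiplications by points of $\Omega$, so they act trivially on homology. Hence $H_*(\Omega;k)=H_*(Bc;k)$, and $H_*(Bc;W)=0$ for every $k$-free $k[G]$-module $W$ with $W_G=0$. For the rack $\bar c$ we have $\Omega=B\bar c$, which gives the first claim.

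Write $k[c]=V\oplus W$, where $V=k[c]^G$ and $W$ is the kernel of $k[c]\to k[\bar c]$. The rack complex of $c$ with coefficients in $k$ is the direct sum of $\bigoplus_pV^{\otimes p}$ and the pieces
\[
\bigoplus_{p}V^{\otimes l}\otimes W\otimes k[c]^{\otimes p},\qquad l\ge0.
\]
In \eqref{eq:rack}, the $j$th term vanishes if all earlier factors are invariant. So $\bigoplus_pV^{\otimes p}$ has zero differential and maps isomorphically to the rack complex of $\bar c$. Each other piece is a subcomplex, isomorphic to a shift of $V^{\otimes l}$ tensored with the rack complex with coefficients in $W$, and hence is acyclic.

Thus $\Omega\to B\bar c$ is a $k$-homology equivalence of simple spaces of finite type. It therefore induces isomorphisms on the finitely generated groups $\pi_j$ after tensoring with $k$. The lemma follows, because $\pi_1\Omega$ has index $|G|$ in $\pi_1Bc$.
\end{proof}

\begin{lemma}\label{lem:exponent}
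If $\Sigma$ is a disc, any $e$ with $\iota_y^e=1$ on $c$ for all $y\in c_1$ is an exponent. If $c$ and $T_0$ are finite, then $e=|c|!\cdot|T_0|!$ is an exponent.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:coloring}, a cluster of equal labels keeps equal labels when moved parallel to the vector field. So it suffices to check a set of generating loops. Passing the other points in $Q$ does not change their labels, since $\iota_y^e=1$. Passing through a band changes $t\in T_0$ by the monodromy of the covering in Theorem~\ref{thm:integral}(1) along an $e$th power, and this monodromy is trivial.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:value}}\label{subsec:value-proof}

Apply Theorem~\ref{thm:stability} to the fibers of $Z\to Y$ and $Z^\flat\to Y$. It shows that increasing $n$ changes neither $Y$ nor the two homology groups. We may therefore take $n$ large. By the Serre spectral sequence, it then suffices to compare the fibers, so we assume $m=0$ and $c=c_1$.

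The spaces $Z^\flat$, for varying $n$, form a Hurwitz module over $\bar c$ whose $0$-set is a point. They are connected and transitive, since $\widetilde\Sigma$ is connected. Let $\bar\cE$ be the space $\cE_0$ of this module, so that $\bar\cE\simeq(B\bar c)^r$. Let $\cE$ be the component of $\cE_0$ containing $Z$. We have a commutative square
\[
\begin{array}{ccc}
\cE&\longrightarrow&Bc\\
\downarrow&&\downarrow\\
\bar\cE&\longrightarrow&B\bar c.
\end{array}
\]
Let $F$ and $\bar F$ be the components of the two horizontal homotopy fibers that receive $Z$ and $Z^\flat$. By Theorem~\ref{thm:integral}(2), it suffices to show that $F\to\bar F$ is a $k$-homology equivalence. Call a group \emph{negligible} if it is finite of order invertible in $k$.

By Theorem~\ref{thm:integral}(1) and Lemma~\ref{lem:rack-space}, every component of the two vertical homotopy fibers has negligible homotopy groups. The same then holds for the homotopy fiber of $F\to\bar F$, so its components are $k$-acyclic. Let $\widehat F\to\bar F$ be the covering corresponding to the image of $\pi_1F$. It follows that $F\to\widehat F$ is a $k$-homology equivalence.

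Next we show that the degree of $\widehat F\to\bar F$ is invertible in $k$. A cluster $y^{(e)}$ may enter through the exit, pass through one band, and leave again. By Definition~\ref{def:exponent}, this is a closed loop in $\cE$. As $y$ varies, these loops represent the $e$th powers of the generators of each factor of $\pi_1(Bc)^r$. So the image of $\pi_1\cE$ in $\pi_1\bar\cE=(\ZZ^{\bar c})^r$ has index dividing a power of $e$. Since $\ker(\pi_1Bc\to\pi_1B\bar c)$ is negligible, the image of
\[
\ker(\pi_1\cE\to\pi_1Bc)\longrightarrow\ker(\pi_1\bar\cE\to\pi_1B\bar c)
\]
has index invertible in $k$. These two kernels are the quotients of $\pi_1F$ and $\pi_1\bar F$ by the images of $\pi_2Bc$ and $\pi_2B\bar c$. The cokernel of $\pi_2Bc\to\pi_2B\bar c$ is negligible, so the degree is invertible in $k$.

Finally, $\bar\cE$ is equivalent to an $H$-space. A component of the homotopy fiber of a map out of a nilpotent space is nilpotent \cite[Theorem II.2.2]{HMR75}, so $\bar F$ is nilpotent. Hence $\widehat F\to\bar F$ is a tower of Galois coverings of nilpotent spaces, each of prime degree invertible in $k$. At each stage the deck group acts nilpotently, and therefore trivially, on homology with coefficients in $k$. By transfer, $\widehat F\to\bar F$ is a $k$-homology equivalence. \qed

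\section{Application to Hurwitz spaces}\label{sec:spaces}

It remains to understand the covering $Y$. We prove Theorem~\ref{thm:twist} and Corollary~\ref{cor:untwisted}, and then give a direct proof of Theorem~\ref{thm:counterexample} that is independent of the rest of the paper.

\subsection{Stable components of the fibers}

Let $\Pi$ be the set of transitive components of the fiber module, in the colimit under multiplication by the word $u$ of Section~\ref{sec:scanning}. By Theorem~\ref{thm:stability}, the group
\[
\Gamma=\langle c_1\mid xy=yx^y\rangle
\]
acts on $\Pi$. This action commutes with that of $B_m(\Sigma)$. For $n\ge3|c_1|$, the fiber of $Y\to\Conf_m(\Sigma)$ is a $B_m(\Sigma)$-orbit in $\Pi$.

Every $\Gamma$-orbit contains the class of a tuple $(z_1,\dots,z_m,t)$ with all $z_j\in c-c_1$. Moreover, replacing one $z_j$ by $z_j^y$, for $y\in c_1$, does not change the $\Gamma$-orbit. Indeed, we can add a suitably labeled point, carry it above $z_1,\dots,z_j$, bring it back beneath $z_j$ and above the others, and remove it.

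\subsection{Proof of Theorem~\ref{thm:twist}}

The image of $c_1$ acts trivially on $c/c_1$. So the fibers of $Z'\to Y_0$ are the connected spaces of configurations with lifts to $\widetilde\Sigma$, and $Z^\flat=Z'\times_{Y_0}Y$.

Fix $p\in\Pi$ in a fiber of $Y\to Y_0$, and let $\alpha\in\pi_1Y_0$. The elements $p$ and $\alpha p$ have the same image in $((c-c_1)/c_1)^m$. By the previous subsection, $\alpha p=g_\alpha p$ for some $g_\alpha\in\Gamma$. The composite in $\Aut(c_1)$ of the actions of all the labels is invariant under braids. Hence $g_\alpha$ lies in the subgroup $C\subset\Gamma$ acting trivially on $c_1$, which is central. Since braids commute with $\Gamma$, the map $\alpha\mapsto g_\alpha$ is a homomorphism to the abelian group $C/\mathrm{Stab}_C(p)$, with kernel $\pi_1Y$. Its image $A$ is finite because $c$ is finite.

Thus $Z^\flat\to Z'$ is an $A$-covering pulled back from $Y_0$. By Lemma~\ref{lem:exponent}, $|G^{c_1}_c|$ is an exponent, and $\Inn(c_1)$ is a quotient of $G^{c_1}_c$. So the theorem follows from Theorem~\ref{thm:value}. \qed

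\subsection{Proof of Corollary~\ref{cor:untwisted}}

In all three cases $c_1$ is a connected rack, so we must show that $Y$ is a colored configuration space. In case (1) it is a point. In case (2), put $G=\Inn(c)$.

In cases (2) and (3), choose for each component of $c$ other than $c_1$ an element $z$ and a word $w$ in $c_1$ such that the block $b=zw$ has trivial product in $G$. Every $\Gamma$-orbit in $\Pi$ contains an element $b_1\cdots b_m\cdot t$ made of such blocks. We lift braids on $m$ points by moving entire blocks. A half twist simply exchanges two blocks. Moving a block through a band fixes $t$ and conjugates the block by an element of $G$. This does not change the class in $\Pi$, because $y\cdot b=b\cdot y=y\cdot b^y$ for $y\in c_1$, and $c_1$ generates $G$. So braids that preserve the colors fix a point in each $\Gamma$-orbit with those colors, and hence fix the whole orbit. \qed

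\subsection{Proof of Theorem~\ref{thm:counterexample}}

Write $(\lambda,\mu)$ for the map $v\mapsto\lambda v+\mu$. Composing maps from left to right, conjugation is given by
\[
(\lambda,\mu)^{(\lambda',\mu')}=(\lambda,\ \lambda'\mu+(1-\lambda)\mu').
\]
The three classes are
\[
c_1=\{(1,\mu):\mu\text{ odd}\},\qquad c_2=\{(5,0),(5,4)\},\qquad c_3=\{(3,\mu):\mu\text{ odd}\}.
\]
Any tuple meeting all three generates $G$, so $Z\subset\CHur_{n,3}$. Define $\phi\colon c\to\ZZ/2$ by letting $\phi=1$ exactly on
\[
(1,3),\quad(1,5),\quad(5,4),\quad(3,3),\quad(3,7).
\]
Conjugation sends $\mu$ to $\lambda'\mu$ on $c_1$, to $\mu+4\mu'$ on $c_2$, and to $\lambda'\mu-2\mu'$ on $c_3$. It follows that for $x\in c_i$ and $y\in c_j$,
\[
\phi(x^y)=\phi(x)+s_{ij},\qquad (s_{ij})=\begin{pmatrix}0&1&1\\1&0&1\\1&0&0\end{pmatrix}.
\]

Consider a braid preserving the three colors, and let $N_{ij}$ count the times that a point of color $i$ passes above a point of color $j$. For $i\ne j$ the number $N_{ij}+N_{ji}$ is even, since each such crossing changes by one the number of pairs in which color $i$ is to the left of color $j$. So the braid changes the sum of $\phi$ over all labels by $N_{23}$. The character $\chi=(-1)^{N_{23}}$ factors through the group $B_{1,2}=\pi_1\Conf_{1,2}$ of braids on the points of colors $2$ and $3$. We have shown that $\chi$ is trivial on $\pi_1Z$.

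The group $B_{1,2}$ has the presentation $\langle a,b\mid(ab)^2=(ba)^2\rangle$. Here $a$ exchanges the two points of color $3$, and $b$ is the full twist of one of them with the point of color $2$. Thus $\chi(a)=1$ and $\chi(b)=-1$. Letting $a$ act on $\QQ$ by $v\mapsto v+1$ and $b$ by $v\mapsto-v$ defines an affine action with linear part $\chi$ and no fixed point. Hence $H^1(B_{1,2};\QQ_\chi)\ne0$.

The class $c_1$ acts trivially on itself and transitively on $c_2$ and on $c_3$. So $c/c_1$ consists of $c_1$ and two further elements, which act on $c_1$ through multiplication by $5$ and by $3$. In the Hurwitz space of $c/c_1$, we can therefore change any one label in $c_1$ arbitrarily, without changing the others, by moving only that point. Hence $\pi_1Z'\to B_{1,2}$ is surjective. It follows that $\chi$ is nontrivial on $\pi_1Z'$ and that $H^1(Z';\QQ_\chi)\ne0$.

The finite covering $Z\to Z'$ factors through the connected double covering defined by $\chi$. By transfer, $H^1(Z;\QQ)$ contains $H^1(Z';\QQ)\oplus H^1(Z';\QQ_\chi)$. \qed

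\section{Further questions}\label{sec:questions}

The slope in Theorem~\ref{thm:stability} is optimal, but we do not claim this for the additive constant $3|c_1|$. How slowly can that constant grow with $|c_1|$?

By Theorem~\ref{thm:stability}, the group $A$ in Theorem~\ref{thm:twist} can be found by a finite computation with $n=3|c_1|$. Is there a formula for it in terms of the homology of $G$ and of the normal subgroup generated by $c_1$?

We have not revisited the arithmetic applications of \cite{LL25b}. It would be interesting to determine the action of Frobenius on the summands of $H_*(Z';\CC[A])$ belonging to nontrivial characters of $A$, after passing to $\ell$-adic coefficients, and to see how they affect counts of $G$-extensions of $\mathbb F_q(t)$ when $c_1$ does not generate $G$.

\begin{thebibliography}{HMR75}

\bibitem[Bia26]{Bia26} A. Bianchi, \emph{Stable rational cohomology splitting of moduli of branched covers of curves}, arXiv:2609.36884.

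\bibitem[Cla11]{Cla11} F. J.-B. J. Clauwens, \emph{The algebra of rack and quandle cohomology}, J. Knot Theory Ramifications \textbf{20} (2011).

\bibitem[DPS01]{DPS01} C. De Concini, C. Procesi, and M. Salvetti, \emph{Arithmetic properties of the cohomology of braid groups}, Topology \textbf{40} (2001).

\bibitem[DT58]{DT58} A. Dold and R. Thom, \emph{Quasifaserungen und unendliche symmetrische Produkte}, Ann. of Math. \textbf{67} (1958).

\bibitem[EG03]{EG03} P. Etingof and M. Gra\~na, \emph{On rack cohomology}, J. Pure Appl. Algebra \textbf{177} (2003).

\bibitem[EL23]{EL23} J. S. Ellenberg and A. Landesman, \emph{Homological stability for generalized Hurwitz spaces and Selmer groups in quadratic twist families over function fields}, arXiv:2310.16286.

\bibitem[EVW12]{EVW12} J. S. Ellenberg, A. Venkatesh, and C. Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields, II}, arXiv:1212.0923 (withdrawn).

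\bibitem[EVW16]{EVW16} J. S. Ellenberg, A. Venkatesh, and C. Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. \textbf{183} (2016).

\bibitem[FRS07]{FRS07} R. Fenn, C. Rourke, and B. Sanderson, \emph{The rack space}, Trans. Amer. Math. Soc. \textbf{359} (2007).

\bibitem[HMR75]{HMR75} P. Hilton, G. Mislin, and J. Roitberg, \emph{Localization of nilpotent groups and spaces}, North-Holland, 1975.

\bibitem[HW10]{HW10} A. Hatcher and N. Wahl, \emph{Stabilization for mapping class groups of $3$-manifolds}, Duke Math. J. \textbf{155} (2010).

\bibitem[LL25a]{LL25a} A. Landesman and I. Levy, \emph{Homological stability for Hurwitz spaces and applications}, arXiv:2503.03861.

\bibitem[LL25b]{LL25b} A. Landesman and I. Levy, \emph{The stable homology of Hurwitz modules and applications}, arXiv:2510.02068, October 2025.

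\bibitem[Ma26]{Ma26} Z. Y. Ma, \emph{Optimal homological stability: bounding secondary terms of Cohen--Lenstra moments and $S_d$-fields over $\mathbb F_q[t]$}, arXiv:2611.23721.

\bibitem[McD75]{McD75} D. McDuff, \emph{Configuration spaces of positive and negative particles}, Topology \textbf{14} (1975).

\bibitem[MS76]{MS76} D. McDuff and G. Segal, \emph{Homology fibrations and the ``group-completion'' theorem}, Invent. Math. \textbf{31} (1976).

\bibitem[Put23]{Put23} A. Putman, \emph{Partial Torelli groups and homological stability}, Algebr. Geom. Topol. \textbf{23} (2023).

\bibitem[RW20]{RW20} O. Randal-Williams, \emph{Homology of Hurwitz spaces and the Cohen--Lenstra heuristic for function fields (after Ellenberg, Venkatesh, and Westerland)}, Ast\'erisque \textbf{422} (2020).

\end{thebibliography}

\end{document}
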